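\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oL}{\overline{\Lambda}}
\newcommand{\oX}{\overline{X}}

\begin{document}

\title{The strong variation of a L\'evy process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the strong $\psi$-variation of an arbitrary real L\'evy process for every gauge $\psi$ satisfying a doubling-type condition. It is the sum of $\psi$ over the jumps plus a linear term, whose slope is given by an integral test. In particular, the paths have finite $2$-variation if and only if the truncated variance is $O(1/\log\log(1/x))$. We also characterize, for every $p>0$, the L\'evy processes of finite $p$-variation in a homogeneous group.
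\end{abstract}

\section{Introduction}\label{s1}

Let $X_t$, $t\ge0$, be a real L\'evy process with Gaussian variance $\sigma^2$ and L\'evy measure $\Lambda$, and let $\psi$ be an increasing function. To a partition $0=t_0<\dots<t_m=T$ attach the sum
\begin{equation}\label{sum}
\sum_{i=1}^m\psi(|X_{t_i}-X_{t_{i-1}}|).
\end{equation}
Write $V_\psi(T)$ for its supremum over all partitions. Write $V^*_\psi(T)$ for the limit, as $\delta\downarrow0$, of its supremum over partitions of mesh at most $\delta$. For $\psi(x)=x^p$ we use the symbols $V_p$ and $V_p^*$. Taylor \cite{Taylor} proved that standard Brownian motion satisfies
\begin{equation}\label{taylor}
V^*_\psi(T)=T\ \text{ a.s.,}\quad\text{where }\psi(x)=\frac{x^2}{2\log\log(x^{-1}\vee e^e)}.
\end{equation}

For processes with jumps the theory mostly concerns powers. Blumenthal and Getoor \cite{BG} and Monroe \cite{Monroe} located the critical exponent. Bretagnolle \cite{Bret} showed that for $\sigma=0$ and $1<p<2$ one has $V_p(T)<\infty$ a.s.\ exactly when $\int(1\wedge|y|^p)\Lambda(\dd y)<\infty$. For $p>2$ the variation is always finite, even for semimartingales (L\'epingle \cite{Lep}). Fristedt and Taylor \cite{FT} treated general $\psi$ for stable processes. Qian \cite{Qian} and Lewko and Lewko \cite{LL} studied the square variation of random walks with finite variance. For L\'evy processes in homogeneous groups, which include the L\'evy rough paths of \cite{Williams,FS}, Chevyrev \cite{Chev} gave necessary conditions and sufficient conditions for finite $p$-variation that agree except at certain borderline exponents.

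These results leave open the exponent $p=2$ for processes without a Gaussian part. The squared jumps are always summable, so they do not decide the matter, and we know of no criterion in the literature. Nor do we know of one for a general pair $(X,\psi)$. We settle both questions, the second under a doubling condition on $\psi$, and we decide the borderline cases in homogeneous groups.

Our method comes from the Darling--Erd\H{o}s theorem of Kevei and Mason \cite{KM}. For a process attracted at zero to a stable law, they find the limit law of $\sup_{t\le s\le1}X_s/a(s)$, where $a$ is the norming function, by comparing it with the same functional of the largest jump. They cut the time axis into geometric blocks and, in each block, remove the jumps above a fraction of the target level. An exponential inequality shows that the truncated process reaches that level so rarely that the errors can be summed over the blocks. We make this comparison at all locations in $[0,T]$ at once. Without regular variation the truncated process need not be negligible. We show that, up to summable errors, it behaves like a Brownian motion with drift, and this adds a linear term to the contribution of the jumps.

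The outcome, Theorem \ref{t2}, is the formula
\[
V_\psi^*(T)=\sum_{0<s\le T}\psi(|\Delta X_s|)+c_\psi T\quad\text{a.s.,}
\]
with an explicit constant $c_\psi\in[0,\infty]$. For the square it reads
\[
V_2^*(T)=\sum_{0<s\le T}(\Delta X_s)^2+2T\limsup_{x\downarrow0}\Big(\sigma^2+\int_{|y|\le x}y^2\Lambda(\dd y)\Big)\log\log\frac1x .
\]
Theorem \ref{t3} identifies the processes that have a gauge with $c_\psi=1$, as in (\ref{taylor}), and Theorem \ref{t4} deals with homogeneous groups. Section \ref{s2} contains the definitions and Section \ref{s3} the statements. The proofs occupy Sections \ref{s4} and \ref{s5}.

\section{Notation}\label{s2}

Let $X$ be a real L\'evy process with triplet $(\gamma,\sigma^2,\Lambda)$, the jumps being compensated on $[-1,1]$. For $0<x\le1$ put $\oL(x)=\Lambda(\{|y|>x\})$ and
\[
A(x)=\gamma-\int_{x<|y|\le1}y\,\Lambda(\dd y),\qquad B(x)=\sigma^2+\int_{|y|\le x}y^2\Lambda(\dd y).
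\]
The L\'evy--It\^o decomposition at level $x$ is
\begin{equation}\label{ito}
X_t=tA(x)+M_t^{(x)}+\sum_{s\le t}\Delta X_s1\{|\Delta X_s|>x\},
\end{equation}
where $M^{(x)}$ is a L\'evy martingale with variance $tB(x)$ and jumps bounded by $x$. For $t>0$ set
\[
F(t,x)=\exp\Big\{-\frac{(x-t|A(x)|)_+^2}{2tB(x)}\Big\}.
\]
When $B(x)=0$, this is read as $1$ if $t|A(x)|\ge x$ and as $0$ otherwise. The function $F$ is nondecreasing in $t$.

A \emph{gauge} is a continuous, strictly increasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$ such that, for some $R>0$,
\begin{equation}\label{gauge}
\psi(\lambda x)\le\lambda^R\psi(x),\qquad x>0,\ \lambda\ge1.
\end{equation}
All positive powers are gauges, and so is the function in (\ref{taylor}). Define
\[
I_\psi=\int\psi(1\wedge|y|)\,\Lambda(\dd y),\qquad
J_\psi(\mu)=\int_0^1F\Big(\frac{\psi(x)}{\mu},x\Big)\frac{\dd\psi(x)}{\psi(x)},
\]
and, with $\inf\emptyset=\infty$,
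\begin{equation}\label{cpsi}
c_\psi=\begin{cases}\inf\{\mu>0:J_\psi(\mu)<\infty\},&\text{if }I_\psi<\infty,\\ \infty,&\text{if }I_\psi=\infty.\end{cases}
\end{equation}

We also consider a separable topological group $G$ whose topology is given by a left-invariant metric $\rho$. We write $e$ for the identity and $\|g\|=\rho(e,g)$. A L\'evy process in $G$ is a c\`adl\`ag process with $X_0=e$ whose increments $X_s^{-1}X_t$ are stationary and independent. Its variations $V_p$ and $V_p^*$ are defined as in (\ref{sum}), with summands $\rho(X_{t_{i-1}},X_{t_i})^p$. A partition has at most $T/\delta$ intervals longer than $\delta$, and the paths are bounded on $[0,T]$. Hence $V_p(T)<\infty$ if and only if $V_p^*(T)<\infty$.

This setting includes the $\psi$-variation. By (\ref{gauge}), $\psi(x)^{1/R}/x$ is nonincreasing, so $\psi^{1/R}$ is subadditive. Therefore
\begin{equation}\label{metric}
\rho(x,y)=\psi(|x-y|)^{1/R}
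\end{equation}
is an invariant metric on $\R$, and $V_\psi$, $V_\psi^*$ are the $R$-variations for this metric.

\section{Results}\label{s3}

The first result reduces the variation to the growth of the process at time zero.

\begin{theorem}\label{t1}
Let $X$ be a L\'evy process in $G$ and let $p>0$. Put
\[
\ell=\limsup_{t\downarrow0}\frac{\|X_t\|^p}{t},
\]
which is a.s.\ a constant in $[0,\infty]$. Then a.s., for all $T>0$,
\[
V_p^*(T)=\sum_{0<s\le T}\rho(X_{s-},X_s)^p+\ell T .
\]
Moreover, $V_p(T)$ is a.s.\ finite if $\ell<\infty$ and a.s.\ infinite if $\ell=\infty$.
\end{theorem}

On the line the constant can be read off from the triplet.

\begin{theorem}\label{t2}
Let $X$ be any real L\'evy process and $\psi$ any gauge. Then a.s.\ $\limsup_{t\downarrow0}\psi(|X_t|)/t=c_\psi$ and, for all $T>0$,
\[
V_\psi^*(T)=\sum_{0<s\le T}\psi(|\Delta X_s|)+c_\psi T.
\]
The paths have finite $\psi$-variation on compact intervals if and only if $I_\psi<\infty$ and $J_\psi(\mu)<\infty$ for some $\mu>0$.
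\end{theorem}

\begin{corollary}\label{c1}
For $\psi(x)=x^2$ one has $c_\psi=2\limsup_{x\downarrow0}B(x)\log\log(1/x)$. Thus a real L\'evy process has finite $2$-variation if and only if
\[
B(x)=O\big(1/\log\log(1/x)\big)\quad\text{as }x\downarrow0.
\]
\end{corollary}

\begin{remark}
Take $\sigma=0$ and a symmetric $\Lambda$ with $B(x)=\theta/\log\log(1/x)$ near zero. The process is purely discontinuous, yet $V_2^*(T)$ exceeds the sum of its squared jumps by $2\theta T$. If instead $B(x)=(\log\log(1/x))^{-1/2}$ near zero, then the $2$-variation is infinite.
\end{remark}

\begin{remark}
The first assertion of Theorem \ref{t2} overlaps with known laws of the iterated logarithm. Bertoin, Doney and Maller \cite{BDM} found $\limsup_{t\downarrow0}|X_t|/\sqrt t$ by means of the integral of $x^{-1}\exp\{-a^2/(2B(x))\}$. Savov \cite{Savov} treated a wide class of norming functions, in analogy with the results of Einmahl and Li \cite{EL} for random walks. We give a direct proof that covers every gauge, with the drift and the Gaussian part included.
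\end{remark}

\begin{remark}
Theorem \ref{t2} decides whether $V_\psi$ is finite for every nondecreasing $\psi$ that is positive on $(0,\infty)$ and satisfies $\psi(0)=\psi(0+)=0$ and $\psi(2x)\le C\psi(x)$. Indeed, $x^{-1}\int_0^x\psi(u)\dd u$ is then a gauge comparable to $\psi$. We make no claim without the doubling condition.

The theorem also extends to $\R^d$, with slope $\sup_{|u|=1}c_\psi(\langle u,X\rangle)$. This follows from Theorem \ref{t1} and (\ref{gauge}), because for each $\eps>0$ there are finitely many unit vectors $u$ with $|z|\le(1+\eps)\max_u|\langle u,z\rangle|$ for all $z$.
\end{remark}

Next we ask when a gauge with a nontrivial linear term exists. Put
\[
h(x)=x^{-2}B(x)+x^{-1}|A(x)|,
\]
and interpret $0/0$ as $\infty$.

\begin{theorem}\label{t3}
Let $X$ be a real L\'evy process. If
\begin{equation}\label{partial}
\liminf_{x\downarrow0}\oL(x)/h(x)=0,
\end{equation}
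then there is a gauge with $c_\psi=1$. If (\ref{partial}) fails, then for every gauge a.s.\ $V^*_\psi(T)=\sum_{0<s\le T}\psi(|\Delta X_s|)$, and this is finite exactly when $I_\psi<\infty$.
\end{theorem}

\begin{remark}
Brownian motion falls under the first alternative, and strictly stable processes of index less than $2$ under the second. So the theorem separates the behavior found in \cite{Taylor} from that found in \cite{FT}. Conditions like (\ref{partial}) are known to govern the existence of exact upper functions; see Kesten \cite{Kesten}, Pruitt \cite{Pruitt} and Fristedt \cite{Fristedt}.
\end{remark}

Finally, let $G$ be a homogeneous group. We recall the facts needed to state the result. In exponential coordinates $G=\R^m$, and there are degrees $1\le d_1\le\dots\le d_m$ for which the maps $x\mapsto(\lambda^{d_i}x_i)_i$, $\lambda>0$, are automorphisms. The product has the form
\[
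(xy)_i=x_i+y_i+\sum_{\alpha,\beta}c_{i\alpha\beta}\,x^\alpha y^\beta .
\]
Here the sum is over nonzero multi-indices with $d(\alpha)+d(\beta)=d_i$, where $d(\alpha)=\sum_j\alpha_jd_j$; see \cite[Chapter 1]{FoSt}. We equip $G$ with a left-invariant metric for which $\|x\|$ is comparable to $\max_i|x_i|^{1/d_i}$. Such a metric exists by \cite{HS}.

By Hunt's theorem \cite{Hunt} and its stochastic form \cite{AK}, every L\'evy process $X$ in $G$ is driven by a L\'evy process $Y$ in $\R^m$ with $\Delta Y_s=X_{s-}^{-1}X_s$. The triplet of $Y$ is that of $X$, read in exponential coordinates. Written for the coordinate functions, the stochastic equation of \cite{AK} is
\begin{equation}\label{sde}
X_t^i=Y_t^i+\sum_{\alpha,\beta}c_{i\alpha\beta}\int_0^tX_{s-}^\alpha\,\dd Z_s^\beta .
\end{equation}
Here $Z^\beta=Y^j$ if $y^\beta=y_j$, and $Z^\beta=[Y^j,Y^k]$ if $y^\beta=y_jy_k$. If $|\beta|\ge3$, then $Z_t^\beta=\sum_{s\le t}(\Delta Y_s)^\beta$.

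\begin{theorem}\label{t4}
Let $X$ be a L\'evy process in a homogeneous group, driven by $Y$, and let $p>0$. Then $X$ has finite $p$-variation if and only if, for each $i$, the real L\'evy process $Y^i$ has finite $(p/d_i)$-variation.
\end{theorem}

\begin{remark}
Together with Theorem \ref{t2}, this is a criterion in terms of the triplet for every $p$, including the borderline exponents left open in \cite{Chev}. For instance, let $G$ be a free nilpotent group over $\R^d$ and let $Y^i=0$ whenever $d_i>1$. Then $X$ is the canonical (Marcus) rough path lift of a L\'evy process in $\R^d$. The lift has finite $2$-variation exactly when each coordinate of that process satisfies the condition of Corollary \ref{c1}.
\end{remark}

\section{Proof of Theorem \ref{t1}}\label{s4}

Write $D(u,v)=\rho(X_u,X_v)$ and
\[
\oX_t=\sup_{s\le t}\|X_s\|,\qquad P_\lambda(t)=\p\big(\oX_t^{\,p}>\lambda t\big).
\]
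The constant $\ell$ is deterministic by Blumenthal's zero-one law, and $\ell=\limsup_{t\downarrow0}\oX_t^{\,p}/t$.

\begin{lemma}\label{l1}
(i) If $\lambda>\ell$, then $\sum_kP_\lambda(cq^k)<\infty$ for all $c>0$ and $q\in(0,1)$. Also $\int_0^1P_\lambda(t)\,\dd t/t<\infty$.

(ii) If $\int_0^1P_\lambda(t)\,\dd t/t<\infty$, then $\ell\le\lambda$.
\end{lemma}

\begin{proof}
Put $s_k=cq^k$. For (i), choose $\mu>\ell$ and $\delta>0$ with $\mu((1+\delta)^{1/p}+\delta^{1/p})^p<\lambda$. The variable
\[
\xi_k=\sup_{r\le s_k}D(\delta s_k,\delta s_k+r)
\]
has the law of $\oX_{s_k}$, and $\xi_k\le\oX_{\delta s_k}+\oX_{(1+\delta)s_k}$. Hence a.s.\ $\xi_k^p\le\lambda s_k$ for all large $k$. If $(1+\delta)q^m\le\delta$, the $\xi_k$ are independent along each residue class modulo $m$. The second Borel--Cantelli lemma now shows that the series converges. For the integral, choose $q$ with $q\lambda>\ell$ and note that $P_\lambda(t)\le P_{q\lambda}(s_k)$ for $t\in[qs_k,s_k]$.

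For (ii), note that $P_{\lambda/q}(s_k)\le P_\lambda(t)$ for $t\in[s_k,s_k/q]$. So $\sum_kP_{\lambda/q}(s_k)<\infty$, and a.s.\ $\oX_{s_k}^{\,p}\le\lambda s_k/q$ eventually. By monotonicity $\ell\le\lambda/q^2$. Let $q\uparrow1$.
\end{proof}

As in Taylor \cite{Taylor}, the lower bound rests on Vitali's covering theorem, and the upper bound on counting the intervals with unusually large increments. Counting by successive exit times is also used in \cite{Lep,Man}.

\medskip\noindent\textbf{Step 1. Lower bound.} By stationarity and Fubini's theorem, a.s.
\[
\limsup_{r\downarrow0}D(s,s+r)^p/r=\ell\quad\text{for Lebesgue almost every }s.
\]
Fix such a path, $T>0$ and a mesh $\delta$. Let $0\le\lambda<\ell$, or $\lambda=0$ if $\ell=0$. Choose jump times $s_1,\dots,s_m\in(0,T]$, and $\eta<\delta$ so small that the intervals $[s_j-\eta,s_j]$ are disjoint and lie in $(0,T]$.

The intervals $[s,s+r]$ with $r\le\delta$ and $D(s,s+r)^p\ge\lambda r$ form a Vitali cover of almost all of $(0,T)$. Hence finitely many of them lie in $(0,T)$, are disjoint from each other and from the $[s_j-\eta,s_j]$, and have total length at least $T-(m+1)\eta$. Complete all these intervals to a partition of mesh at most $\delta$. Its sum is at least
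\[
\sum_{j\le m}D(s_j-\eta,s_j)^p+\lambda\,(T-(m+1)\eta).
\]
Let $\eta\downarrow0$, then $\delta\downarrow0$, and then exhaust the jumps and let $\lambda\uparrow\ell$. This gives the lower bound. It also proves the theorem when $\ell=\infty$.

\medskip\noindent\textbf{Step 2. Counting steep intervals.} Let $\ell<\mu<\infty$ and $q\in(0,1)$. Put $y_k=q^k$ and $t_k=y_k^p/\mu$. Let $N_k$ be the largest number of non-overlapping intervals $[u,v]\subset[0,T]$ such that
\begin{equation}\label{steep}
v-u\le t_k,\qquad D(u,v)>y_k .
\end{equation}
We claim that
\begin{equation}\label{count}
\sum_kt_kN_k<\infty\quad\text{a.s.}
\end{equation}
Choose $\eps\in(0,1/2)$ and then $\delta>0$ so small that $\mu(1-\eps)^p/(1+\delta)>\ell$ and $\mu\eps^p/\delta>\ell$. By Lemma \ref{l1}(i) the numbers
\[
\pi_k=\p\big(\oX_{\delta t_k}>\eps y_k\big)+\p\big(\oX_{(1+\delta)t_k}>(1-\eps)y_k\big)
\]
are summable.

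Divide the time axis into cells of length $\delta t_k$, and consider non-overlapping intervals satisfying (\ref{steep}) with left endpoints in the cell $[0,\delta t_k)$. By the triangle inequality, such an interval exists with probability at most $\pi_k$. All but at most one of them lie inside $[0,\delta t_k]$. To count these, let $\tau_0=0$ and
\[
\tau_{i+1}=\inf\{r>\tau_i:D(\tau_i,r)>y_k/2\}.
\]
If $D(u,v)>y_k$, then $(u,v]$ contains some $\tau_i$. By the strong Markov property and right continuity,
\[
\p(\tau_m\le\delta t_k)\le\p\big(\oX_{\delta t_k}\ge y_k/2\big)^m\le\pi_k^m .
\]
Once $\pi_k\le1/2$, the number of intervals starting in the cell is therefore bounded by a variable of mean at most $3\pi_k$. The same holds for every cell. So $t_kN_k$ is bounded by a variable of mean at most $3(T/\delta+t_k)\pi_k$, and (\ref{count}) follows.

\medskip\noindent\textbf{Step 3. Upper bound.} Fix a path satisfying (\ref{count}), an integer $k_0$, and a partition of $[0,T]$. Put $\mu'=\mu q^{-p}$. We sort the intervals $[u,v]$ of the partition into three classes.

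Those with $D(u,v)^p\le\mu'(v-u)$ contribute at most $\mu'T$ in total.

Any other interval with $y_k<D(u,v)\le y_{k-1}$ satisfies (\ref{steep}), because $y_{k-1}^p=\mu't_k$. So the other intervals with $D(u,v)\le y_{k_0}$ contribute at most $\mu'\sum_{k>k_0}t_kN_k$.

The remaining intervals have $D(u,v)>y_{k_0}$. The path has finitely many jumps larger than $y_{k_0}/2$ in $(0,T]$. If the mesh is small enough, then for each remaining interval, $(u,v]$ contains one of these jumps. The increment over such an interval tends to the size of its jump as the mesh tends to zero. Consequently
\[
V_p^*(T)\le\mu'T+\mu'\sum_{k>k_0}t_kN_k+\sum_{0<s\le T}\rho(X_{s-},X_s)^p\,1\{\rho(X_{s-},X_s)>y_{k_0}/2\}.
\]
The right side is finite. Let $k_0\to\infty$, and then $\mu\downarrow\ell$ and $q\uparrow1$ along sequences. Since $N_k$ is monotone in $T$, one null set serves for all $T$. \qed

\section{Proofs of Theorems \ref{t2}, \ref{t3}, and \ref{t4}}\label{s5}

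\subsection{Two-sided tail inequalities for real L\'evy processes}

For an integer $n\ge3$ put
\[
\kappa(t,x)=t\int\Big(1\wedge\frac{|y|}{x}\Big)^n\Lambda(\dd y).
\]
Part (i) below takes the place of Proposition 1 and Corollary 1 of \cite{KM}. It is an inequality of Fuk--Nagaev type \cite{FN}. Part (ii) is a converse, obtained by iterating Lindeberg's interpolation.

\begin{proposition}\label{prop}
Let $n\ge3$ and $0<\eps<1/2$. There is $C=C(n,\eps)$ such that the following hold for every real L\'evy process $X$ and all $t>0$, $0<x\le1$.

(i) If $|H|\le1$ and $H$ is predictable for a filtration in which $X$ is a L\'evy process, then
\[
\p\Big(\sup_{s\le t}\Big|\int_0^sH\,\dd X\Big|>(1+5\eps)x\Big)\le C\big(F(t,x)+\kappa(t,x)\big).
\]

(ii) We have
\[
F(t,x)\le C\Big(\p\Big(\sup_{s\le t}|X_s|>(1-2\eps)x\Big)+\kappa(t,x)\Big).
\]
\end{proposition}

\begin{proof}
Replacing $X_s$ by $X_{ts}/x$, we may take $t=x=1$. Changing the sign of $X$, we may assume $a:=A(1)\ge0$. Write $b=B(1)$, $\kappa=\kappa(1,1)$ and $F=\exp\{-(1-a)_+^2/(2b)\}$. The value of $C$ may change from line to line.

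(i) We may assume $a<1$ and $\kappa\le\eps^{n+1}$, since otherwise the bound is trivial. The probability of a jump of absolute value larger than $\eps$ in $[0,1]$ is at most $\oL(\eps)\le\eps^{-n}\kappa$. Also $|A(\eps)-a|\le\oL(\eps)\le\eps$. By (\ref{ito}) it suffices to bound $\p(\sup_{s\le1}N_s>z)$, where
\[
N_s=\int_0^sH\,\dd M^{(\eps)},\qquad z=1-a+4\eps,
\]
and then to replace $H$ by $-H$. If $b=0$, then $N=0$, so let $b>0$.

Doob's inequality for the exponential local martingale of $\theta N$ gives, for $\theta>0$,
\[
\p\Big(\sup_{s\le1}N_s>z\Big)\le e^{-\theta z+\Phi(\theta)},\qquad
\Phi(\theta)=\frac{\theta^2\sigma^2}2+\int_{|y|\le\eps}\big(e^{\theta|y|}-1-\theta|y|\big)\Lambda(\dd y).
\]
Where $\theta|y|\le\eps$, the integrand is at most $e^\eps\theta^2y^2/2$. Elsewhere it is at most $e^{\eps\theta}(\theta|y|/\eps)^n\le Ce^{2\eps\theta}|y|^n$. Hence
\[
\Phi(\theta)\le e^\eps\theta^2b/2+C\kappa e^{2\eps\theta}.
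\]
Take $\theta=\min\{e^{-\eps}z/b,\ (2\eps)^{-1}\log(1/\kappa)\}$. Then $\Phi(\theta)\le\theta z/2+C$, so
\[
\p\Big(\sup_{s\le1}N_s>z\Big)\le C\exp\Big\{-\frac{e^{-\eps}z^2}{2b}\Big\}+C\kappa^{z/(4\eps)}.
\]
The first term is at most $CF$, because $z\ge(1+4\eps)(1-a)$ and $(1+4\eps)^2\ge e^\eps$. The second is at most $C\kappa$, because $z\ge4\eps$.

(ii) We may assume $\kappa\le1$. Suppose first that $b\le1$. Let $M=M^{(1)}$, and let $W$ be an independent Brownian motion with variance $b$ per unit time. Put
\[
U_u=M_u+W_{1-u},\qquad S(z)=\sup_{0\le u\le1}\p(U_u>z),\qquad\eta=\frac{\eps}{2n}.
\]
Given $z\in\R$, take a smooth $f$ with $1_{[z,\infty)}\le f\le1_{(z-\eta,\infty)}$ whose first three derivatives are bounded by $C$. Subtracting the generators of $M$ and $W$ gives
\[
\frac{\dd}{\dd u}\E f(U_u)=\E\int_{|y|\le1}\Big[f(U_u+y)-f(U_u)-yf'(U_u)-\frac{y^2}2f''(U_u)\Big]\Lambda(\dd y).
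\]
The absolute value of the bracket is at most $C|y|^3\,1\{U_u>z-2\eta\}$ for $|y|\le\eta$, and at most $C|y|^n$ for $\eta<|y|\le1$. By H\"older's inequality,
\[
\int_{|y|\le1}|y|^3\Lambda(\dd y)\le b^{(n-3)/(n-2)}\kappa^{1/(n-2)}\le\kappa^{1/(n-2)}.
\]
Integrating from $u$ to $1$, we obtain
\[
S(z)\le\p(M_1>z-\eta)+C\kappa+C\kappa^{1/(n-2)}S(z-2\eta).
\]
Apply this inequality $n-2$ times and then use $S\le1$. The result is
\[
\p(W_1>z)\le S(z)\le C\big(\p(M_1>z-\eps)+\kappa\big).
\]
Now take $z=1-a-\eps$. Since $X_1=a+M_1$ outside an event of probability at most $\kappa$,
\[
\p(W_1>1-a-\eps)\le C\big(\p(X_1>1-2\eps)+\kappa\big).
\]
The left side is at least $\eps(2\pi)^{-1/2}F$. This is clear if $b=0$ or $1-a\le\eps$. Otherwise integrate the normal density over the interval of length $\eps\sqrt b$ starting at $1-a-\eps$, which lies in $(0,1-a]$.

If $b>1$, apply the case just proved to $X_{s/b}$. Its parameters are $a/b$, $1$ and $\kappa/b$, so its value of $F$ is at least $e^{-1/2}$. Since $F\le1$, (ii) follows.
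\end{proof}

\subsection{Summing the errors over all scales}

\begin{lemma}\label{l2}
Let $\psi$ be a gauge with $I_\psi<\infty$, and let $n>R$. Then for every $\mu>0$
\[
\int_0^1\kappa\Big(\frac{\psi(x)}\mu,x\Big)\frac{\dd\psi(x)}{\psi(x)}<\infty .
\]
\end{lemma}

\begin{proof}
The integral equals $\mu^{-1}\int\Lambda(\dd y)\int_0^1(1\wedge|y|/x)^n\,\dd\psi(x)$. For $|y|\ge1$ the inner integral is $\psi(1)$. For $|y|<x\le1$, (\ref{gauge}) gives $|y|/x\le(\psi(|y|)/\psi(x))^{1/R}$. So for $|y|<1$ the inner integral is at most $\psi(|y|)\,(1+R/(n-R))$.
\end{proof}

\subsection{Proof of Theorem \ref{t2} and Corollary \ref{c1}}

Apply Theorem \ref{t1} with the metric (\ref{metric}) and $p=R$. Then $\ell=\limsup_{t\downarrow0}\psi(|X_t|)/t$ and
\[
P_\lambda(t)=\p\Big(\psi\Big(\sup_{s\le t}|X_s|\Big)>\lambda t\Big).
\]
It only remains to prove that $\ell=c_\psi$.

If $I_\psi=\infty$, then $\sum_{s\le1}\psi(|\Delta X_s|)=\infty$ a.s., by the usual criterion for Poisson sums. The variation is then infinite, so $\ell=\infty$ by Theorem \ref{t1}.

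Let $I_\psi<\infty$ and fix an integer $n>R\vee2$. Given $\mu>0$, link the variables by $t=\psi(x)/\mu$, so that $\dd t/t=\dd\psi(x)/\psi(x)$.

Suppose $J_\psi(\mu)<\infty$, and put $\lambda=(1+5\eps)^R\mu$. By (\ref{gauge}) and Proposition \ref{prop}(i) with $H=1$,
\[
P_\lambda(t)\le\p\Big(\sup_{s\le t}|X_s|>(1+5\eps)x\Big)\le C\big(F(t,x)+\kappa(t,x)\big).
\]
By Lemma \ref{l2} the right side is integrable against $\dd t/t$ near zero. Lemma \ref{l1}(ii) gives $\ell\le\lambda$. As $\eps$ and $\mu$ were arbitrary, $\ell\le c_\psi$.

Conversely, suppose $\mu>\ell$, and choose $\eps$ with $\lambda=(1-2\eps)^R\mu>\ell$. By (\ref{gauge}), $\psi((1-2\eps)x)\ge\lambda t$. So Proposition \ref{prop}(ii) gives
\[
F(t,x)\le C\big(P_\lambda(t)+\kappa(t,x)\big).
\]
Lemmas \ref{l1}(i) and \ref{l2} show that $J_\psi(\mu)<\infty$. Hence $c_\psi\le\ell$, and the theorem is proved.

For $\psi(x)=x^2$ we have $I_\psi<\infty$, and $xA(x)\to0$ by dominated convergence. Since
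\[
F(x^2/\mu,x)=\exp\Big\{-\frac{(\mu-x|A(x)|)_+^2}{2\mu B(x)}\Big\},
\]
the constant $c_\psi$ is the infimum of those $\mu$ for which
\[
\int_0^\infty\exp\Big\{-\frac{\mu}{2B(e^{-u})}\Big\}\dd u<\infty .
\]
The integrand is nonincreasing. If the integral converges, the integrand is therefore eventually at most $1/u$, that is, $\mu\ge2B(e^{-u})\log u$ for large $u$. If $\mu>2\limsup_{u\to\infty}B(e^{-u})\log u$, the integrand is eventually at most $u^{-1-\delta}$ for some $\delta>0$. This proves Corollary \ref{c1}. \qed

\subsection{Proof of Theorem \ref{t3}}

Suppose first that (\ref{partial}) fails, so that $h(x)\le K\oL(x)$ for some $K$ and all small $x$. If $I_\psi=\infty$, both sides of the asserted identity are infinite. Let $I_\psi<\infty$. Separating the cases $t|A(x)|\ge x/2$ and $t|A(x)|<x/2$, and using $e^{-1/u}\le u$, we get $F(t,x)\le8t\,h(x)$. For small $x$ this is at most $8K\kappa(t,x)$. By Lemma \ref{l2}, $J_\psi(\mu)<\infty$ for every $\mu$, so $c_\psi=0$.

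Now assume (\ref{partial}). It suffices to find a gauge with $0<c_\psi<\infty$, since dividing it by $c_\psi$ makes the constant $1$.

\medskip\noindent\textbf{Step 1. Construction.} Put $g(z)=\int(1\wedge|y|/z)^3\Lambda(\dd y)$. For each $K>1$ there are arbitrarily small $x$ with $\oL(x)<K^{-3}h(x)$. For such $x$ and $z=Kx$,
\[
g(z)\le\frac{xB(x)}{z^3}+\oL(x)\le2K^{-3}h(x),\qquad
h(z)\ge K^{-2}h(x)-\oL(x)\ge(K^{-2}-K^{-3})h(x).
\]
So $g(z)/h(z)\to0$ along some sequence $z\downarrow0$. Along it $h(z)\to\infty$. Indeed, $g$ is bounded away from zero near $0$ if $\Lambda\ne0$, and $h(z)=\sigma^2/z^2+|\gamma|/z$ if $\Lambda=0$.

We choose $z_j\le1$, $j\ge1$, from this sequence. With $L_j=\log(j+2)$ and $g_j=g(z_j)$, define $t_j$ by
\begin{equation}\label{tj}
\frac{t_j|A(z_j)|}{z_j}+\frac{L_jt_jB(z_j)}{z_j^2}=1.
\end{equation}
Since $t_j\le1/h(z_j)$, the $z_j$ can be chosen inductively so that
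\[
z_{j+1}\le z_j/2,\qquad t_{j+1}\le t_j/2,\qquad t_jg_j\le2^{-j}.
\]
Set
\[
\psi(x)=x^3+\sum_{j\ge1}\psi_j(x),\qquad\psi_j(x)=t_j(1\wedge x/z_j)^3 .
\]
This is a gauge with $R=3$. We have $I_\psi<\infty$ because $\sum_jt_jg_j<\infty$.

\medskip\noindent\textbf{Step 2. The constant is finite.} Let $m_j(x)=\min(x/z_j,z_j/x)$. Then $\sum_jm_j(x)\le\sum_jm_j(x)^{1/2}\le7$. For $x\le z_j$ we have $|A(x)-A(z_j)|\le z_j^3g_j/x^2$, and for $z_j\le x\le1$ we have $|A(x)-A(z_j)|\le xg_j$. With (\ref{tj}) this yields, for $0<x\le1$,
\[
\frac{\psi_j(x)|A(x)|}{x}\le m_j(x)+2^{-j},\qquad
\frac{\psi_j(x)B(x)}{x^2}\le\frac{m_j(x)}{L_j}+r_j(x),
\]
where $r_j(x)=t_jx^{-2}(B(x)-B(z_j))_+$. By Fubini's theorem, $\int_0^1r_j(x)\,\dd x/x\le t_j\oL(z_j)\le2^{-j}$. Summing over $j$, we find that $\psi(x)|A(x)|/x$ is bounded on $(0,1]$, say by $K_0$, and that
\[
\frac{\psi(x)B(x)}{x^2}\le w(x)+r(x),\qquad w(x)=7\max_j\frac{m_j(x)^{1/2}}{L_j},\qquad\int_0^1r(x)\frac{\dd x}x<\infty,
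\]
with $r(x)=xB(x)+\sum_jr_j(x)$. For $\mu\ge\max(2K_0,336)$ it follows that
\begin{align*}
F(\psi(x)/\mu,x)&\le\exp\Big\{-\frac{\mu}{8(w(x)+r(x))}\Big\}
\le\exp\Big\{-\frac{\mu}{16w(x)}\Big\}+\frac{16\,r(x)}\mu\\
&\le\sum_j\exp\big\{-3L_jm_j(x)^{-1/2}\big\}+r(x)
\le\sum_j\frac{\exp\{-m_j(x)^{-1/2}\}}{(j+2)^2}+r(x).
\end{align*}
The last expression is integrable against $\dd x/x$, and $\dd\psi/\psi\le3\,\dd x/x$ by (\ref{gauge}). So $J_\psi(\mu)<\infty$.

\medskip\noindent\textbf{Step 3. The constant is positive.} Let $x\in[z_j/2,z_j]$. Then $\psi(x)\ge t_j/8$, and
\[
|A(x)-A(z_j)|\le4z_jg_j,\qquad B(z_j)-B(x)\le2z_j^2g_j.
\]
One of the two terms in (\ref{tj}) is at least $1/2$. So for large $j$, either $t_j|A(x)|\ge z_j/4$ or $L_jt_jB(x)\ge z_j^2/4$. For $\mu=1/32$, the first case gives $F(\psi(x)/\mu,x)=1$, and the second gives $F(\psi(x)/\mu,x)\ge e^{-L_j/2}$.

On this interval $\psi(x)=P_j(x/z_j)^3+Q_j$ with constants $P_j\ge t_j\ge Q_j=\sum_{i>j}t_i$. Hence $\psi(z_j)/\psi(z_j/2)\ge16/9$. For large $j$, the interval thus contributes at least $(j+2)^{-1/2}\log(16/9)$ to $J_\psi(1/32)$. The intervals do not overlap, so $J_\psi(1/32)=\infty$ and $c_\psi\ge1/32$. \qed

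\subsection{Proof of Theorem \ref{t4}}

All $O$-symbols below are almost sure and refer to $t\downarrow0$.

\begin{lemma}\label{l3}
Let $\theta,\zeta>0$. Let $Z$ be a real L\'evy process with $Z_t=O(t^\zeta)$. Let $H$ be predictable, for a filtration in which $Z$ is a L\'evy process, with $\sup_{0<s\le1}s^{-\theta}|H_s|<\infty$ a.s. Then $\int_0^tH\,\dd Z=O(t^{\theta+\zeta})$.
\end{lemma}

\begin{proof}
Truncate $H_s$ at $\pm Ls^\theta$. On an event whose probability tends to $1$ as $L\to\infty$, this changes neither $H$ nor the integral on $[0,1]$. So we may assume $|H_s|\le Ls^\theta$.

By Theorem \ref{t2} for $Z$ and $\psi(x)=x^{1/\zeta}$, we have $I_\psi<\infty$ and $J_\psi(\mu)<\infty$ for some $\mu$. Apply Proposition \ref{prop}(i) on $[0,t]$ to the integrand $H/(Lt^\theta)$, with $x=(\mu t)^\zeta$ and $\eps=1/5$. Together with Lemma \ref{l2} this gives
\[
\int_0^1\p\Big(\sup_{s\le t}\Big|\int_0^sH\,\dd Z\Big|>2L\mu^\zeta t^{\theta+\zeta}\Big)\frac{\dd t}t<\infty .
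\]
We can therefore pick one $t$ in each interval $[2^{-k},2^{-k+1}]$ so that these probabilities are summable. The Borel--Cantelli lemma and the monotonicity of the supremum finish the proof.
\end{proof}

By Theorem \ref{t1}, $X$ has finite $p$-variation if and only if $X_t^i=O(t^{d_i/p})$ for all $i$. Likewise, $Y^i$ has finite $(p/d_i)$-variation if and only if $Y_t^i=O(t^{d_i/p})$. By induction on the degree, it suffices to prove the following: if both $X^j_t$ and $Y^j_t$ are $O(t^{d_j/p})$ for all $j$ with $d_j<d_i$, then
\begin{equation}\label{ind}
X_t^i-Y_t^i=O(t^{d_i/p}).
\end{equation}

Consider one term of (\ref{sde}). The multi-indices $\alpha$ and $\beta$ involve only coordinates of degree less than $d_i$. Hence $X_{t-}^\alpha=O(t^{d(\alpha)/p})$. We claim that the real L\'evy process $Z^\beta$ satisfies
\begin{equation}\label{zb}
Z_t^\beta=O(t^{d(\beta)/p}).
\end{equation}
For $|\beta|=1$ this is the hypothesis. For $|\beta|\ge2$, Theorem \ref{t1} reduces (\ref{zb}) to the finiteness of the $q$-variation of $Z^\beta$, where $q=p/d(\beta)$. If $q\ge1$ this holds because $Z^\beta$ has bounded variation on compact intervals.

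Let $q<1$. The process $Z^\beta$ can have a continuous part only if $y^\beta=y_jy_k$ and both $Y^j$ and $Y^k$ have Gaussian components. By Corollary \ref{c1} they would then have infinite $2$-variation, so the hypothesis would force $p>2d_j$ and $p>2d_k$. This contradicts $q<1$. Thus $Z^\beta$ is the sum of its jumps. As $x^q$ is subadditive, the $q$-variation of $Z^\beta$ on $[0,1]$ is at most
\[
\sum_{s\le1}|(\Delta Y_s)^\beta|^q\le\sum_{j:\,\beta_j>0}\ \sum_{s\le1}|\Delta Y_s^j|^{p/d_j}.
\]
This is finite by the hypothesis and Theorem \ref{t1}, which proves (\ref{zb}).

Lemma \ref{l3} now shows that each integral in (\ref{sde}) is $O(t^{(d(\alpha)+d(\beta))/p})=O(t^{d_i/p})$. This is (\ref{ind}). \qed

\end{document}
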